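\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
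\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\hf}{\mathbf{f}}
\newcommand{\h}{\mathrm{H}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\eord}{e_{\mathrm{ord}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Stark--Heegner points are Selmer classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve, let $p\geq5$ be a prime of multiplicative reduction with $E[p]$ irreducible, and let $K$ be a real quadratic field satisfying the Stark--Heegner hypothesis. We prove that each of Darmon's Stark--Heegner points is the restriction of a global Selmer class over the predicted ring class field, and that these classes obey Shimura reciprocity. We also prove that if the point attached to a non-quadratic ring class character is non-zero, then the corresponding Selmer group is one-dimensional. Earlier work reached one of the two Frobenius components of the point, under a non-vanishing hypothesis. We reach the other by deforming weight one theta series at auxiliary primes, and we prove the required non-vanishing.
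\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When the $L$-function of an elliptic curve vanishes at its centre, the Birch and Swinnerton-Dyer conjecture asks for a point of infinite order, and the Bloch--Kato conjecture asks for a non-zero Selmer class. Over ring class fields of imaginary quadratic fields, Heegner points supply both in analytic rank one. For real quadratic fields, Darmon \cite{Dar01} used $p$-adic integration to define \emph{Stark--Heegner points}, local points that should play the same role. His construction was carried over to higher weight by Rotger and Seveso \cite{RS12}, and to Bianchi forms by Venkat and Williams \cite{VW21}. In those settings the conjecture takes a cohomological form \cite[\S6.2]{VW21}: the local class should be the restriction of a global Selmer class, and the global classes should obey a Shimura reciprocity law.

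The cases of this conjecture that we know of in the literature all concern quadratic ring class characters, where one can compare with classical Heegner points or cycles. In this paper we prove it for all ring class characters in Darmon's original setting, under mild conditions on $p$. We also prove an analogue of Kolyvagin's rank one theorem.

\subsection{Set-up}
Fix embeddings of $\overline\Q$ into $\mathbb{C}$ and $\overline\Q_p$. Let $E/\Q$ be an elliptic curve of conductor $pM$, with $p\nmid M$, and let $f=\sum a_nq^n$ be its newform. \emph{We assume throughout that $p\geq5$ and that $E[p]$ is irreducible.} Let $K$ be a real quadratic field of discriminant $D$ satisfying the \emph{Stark--Heegner hypothesis}:
\begin{itemize}
\item $p$ is inert in $K$;
\item every prime dividing $M$ splits in $K$.
\end{itemize}
Let $q_E$ be the Tate period and $\log_E$ the branch of the logarithm that kills it. Via Tate's uniformisation, $\log_E$ identifies $E(K_p)\widehat\otimes\Q_p=\h^1_f(K_p,V_pE)$ with $K_p$.

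\subsection{Stark--Heegner points}\label{sec:SH}
Let $\Gamma\subset\mathrm{SL}_2(\Z[1/p])$ be the group of matrices that are upper triangular modulo $M$, and fix a sign $w$. There is a $\Gamma$-equivariant modular symbol $\mu_f\{r\to r'\}$, valued in measures of total mass zero on $\mathbb{P}^1(\Q_p)$, whose value on $\Z_p$ is the modular symbol of $f$ of sign $w$. Darmon's indefinite integral $I(z;r,r')$ is a function of a point $z$ of the $p$-adic upper half-plane and two cusps. It is $\Gamma$-invariant, is additive in the cusps, and satisfies
\[
I(z;r,r')-I(z';r,r')=\int_{\mathbb{P}^1(\Q_p)}\log_E\Big(\frac{x-z}{x-z'}\Big)\,d\mu_f\{r\to r'\}(x);
\]
see \cite{Dar01} and \cite[\S1]{BD09}. Since $\Gamma$ has finite abelianisation, these properties determine the values $I(z;r,\gamma r)$ for $\gamma\in\Gamma$.

For $\tau\in K\smallsetminus\Q$, let $\gamma_\tau$ be the generator of $\mathrm{Stab}_\Gamma(\tau)/\pm1$ that acts on $\binom{\tau}{1}$ with eigenvalue greater than $1$. The Stark--Heegner point $P_\tau\in E(K_p)\widehat\otimes\Q_p$ is given by
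\[
\log_EP_\tau=I(\tau;r,\gamma_\tau r).
\]
Call $\tau$ an \emph{RM point} if its discriminant is prime to $p$. Every $\tau$ is carried to an RM point by a matrix over $\Z[1/p]$, upper triangular modulo $M$, whose determinant is a power of $p$. This changes $P_\tau$ at most by a sign, so it is enough to consider RM points.

To an RM point we attach the pair of lattices $\mathcal{L}_\tau=(\Z+\Z\tau\supset\Z+\Z M\tau)$, oriented by the basis $(1,\tau)$. Let $\cO_\tau$ be the order stabilising both lattices and $H_\tau$ its narrow ring class field. Then $H_\tau\subset K_p$. For $\fb\in\mathrm{Pic}^+(\cO_\tau)$, the oriented pair $\fb\mathcal{L}_\tau$ is homothetic to $\mathcal{L}_{\fb*\tau}$ for an RM point $\fb*\tau$, unique modulo $\Gamma_0(M)$. Write $\sigma_\fb\in\mathrm{Gal}(H_\tau/K)$ for the arithmetic Artin symbol. For a character $\chi$ of $\mathrm{Pic}^+(\cO_\tau)$, put
\[
P_\chi=\sum_\fb\chi(\fb)^{-1}P_{\fb*\tau}.
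\]

\subsection{Main results}
Darmon conjectures that the following holds with $\mathcal{S}_\tau$ a global point.

\begin{mainthm}[Global rationality and Shimura reciprocity]\label{thm:A}
For every RM point $\tau$ there is a Selmer class $\mathcal{S}_\tau\in\h^1_f(H_\tau,V_pE)$ such that
\[
\res_p\big(\sigma_\fb^{-1}\mathcal{S}_\tau\big)=P_{\fb*\tau}\qquad\text{for all }\fb\in\mathrm{Pic}^+(\cO_\tau).
\]
In particular, if the $p$-primary Tate--Shafarevich group of $E/H_\tau$ is finite, then $P_\tau$ comes from $E(H_\tau)\otimes\Q_p$.
\end{mainthm}

\begin{mainthm}[Rank one]\label{thm:B}
If $\chi^2\neq1$ and $P_\chi\neq0$, then $\h^1_f(K,V_pE\otimes\chi)$ is one-dimensional, and $\res_p$ maps it isomorphically onto the line through $P_\chi$. In particular, $\chi$ occurs at most once in $E(H_\tau)\otimes\overline\Q$.
\end{mainthm}

Neither theorem needs an auxiliary non-vanishing hypothesis, because of the following result.

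\begin{mainthm}[Non-vanishing]\label{thm:C}
For each sign $w$ there is an RM point $\tau\in K$ such that $\Tr_{K_p/\Q_p}(\log_EP_\tau)\neq0$.
\end{mainthm}

\subsection{Outline of the proof}
The element $\log_EP_\chi$ has two components under $\mathrm{Gal}(K_p/\Q_p)$. The invariant one is the derivative of a toric period of $f$ in the direction of the weight. The anti-invariant one ought to be its derivative in the anticyclotomic direction, but the fundamental unit prevents $K$ from having an anticyclotomic $\Z_p$-extension. Modulo $p^k$, we remove this obstruction by allowing ramification at an auxiliary inert prime.

\subsubsection{The analytic half}
A product of two toric periods of $f$ is a triple product period of $f$ against two weight one theta series of $K$. The anticyclotomic deformations of these theta series are not ordinary at $p$. In \S\ref{sec:deform} we make them ordinary by adding a non-dihedral deformation. The key point, proved in \S\ref{sec:geodesics}, is that this correction does not change the triple product period to first order. The leading term of an \emph{ordinary} triple product $p$-adic $L$-function therefore contains both components of $P_\chi$.

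\subsubsection{The Galois half}
The reciprocity law for diagonal classes, in an integral form derived in Appendix \ref{app}, produces a global cohomology class modulo $p^k$. In \S\ref{sec:global} we let $k\to\infty$ and express the same leading term through both components of the restriction of this class to $K_p$. Comparing the two expressions gives Theorem \ref{thm:A}. The class also deforms in further tame directions, and this gives Theorem \ref{thm:B}.

\subsection{Comparison to relevant literature}
For quadratic characters, rationality results go back to Bertolini and Darmon \cite{BD09}; see also \cite{Mok21}, and \cite{Sev12} in higher weight. The closest results to ours are those of Darmon--Rotger \cite{DR22a} and Bertolini--Seveso--Venerucci \cite{BSV22b}. They account for the invariant component of $\log_EP_\chi$ by a Selmer class, assuming that an auxiliary Stark--Heegner point is non-zero. We use their diagonal classes and their reciprocity law \cite{DR22b,BSV22a}, and the coefficient of $s^2$ in \eqref{eq:galois side} is essentially their formula. One component cannot show that $P_\chi$ itself lies in the image of the Selmer group, since that is a statement about the ratio of the two.

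Several other ideas have precedents. Auxiliary tame primes are used by Dasgupta and Kakde \cite{DK24} to pass from the norm of a Gross--Stark unit to the unit itself. Darmon, Pozzi and Vonk \cite{DPV24} make the same passage using first order deformations in weight one. Taking limits over auxiliary primes comes from Taylor--Wiles patching; for its use with Euler systems see \cite{Swe20}, and for tame ring class deformations of Heegner points see \cite{Notes26}. The computation in \S\ref{sec:intersection} is the geometric side of Jacquet's relative trace formula \cite{Jac86}, and a related identity for indefinite theta series appears in \cite{DHRV22}.

\section{Preliminaries and modular symbols}\label{sec:prelim}

\subsection{Notation}
Let $L\supset K_p$ be a sufficiently large finite extension of $\Q_p$, with ring of integers $\oo$, and put $V=V_pE\otimes L$. For $x\in K_p\otimes_{\Q_p}L$, let $x^+$ and $x^-$ be the sum and the difference of its images in $L$ under the inclusion of $K_p$ and its conjugate. Write $\N$ for the norm of $K/\Q$ and $\eta_K$ for its quadratic character. Let $u>1$ generate the totally positive units of $K$.

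Artin maps send uniformisers to arithmetic Frobenius elements. A \emph{ring class character} will mean a finite order character of $\A_K^\times/K^\times\A_\Q^\times$ unramified at $p$. It is either totally even or totally odd; we call this its \emph{parity}.

We work with the rings
\[
R=L[s,\eps_0,\dots,\eps_\ell]/(s^3,\ s^2\eps_i,\ \eps_i\eps_j),\qquad R^\circ=\oo[p^{-j_0}s,\eps_0,\dots,\eps_\ell]\subset R,\qquad A_k=R^\circ/p^k.
\]
For Theorem \ref{thm:A} one can take $\ell=0$. The augmentation ideal $\fa$ of any of these rings satisfies $\fa^3=0$. Put $\theta(z)=\exp(s\log z)$ for $z\in\Z_p^\times$.

The Hida family through $f$ is \'etale over weight space at $f$. Its expansion in the weight $2+2s$ is an eigenform $\hf$, and we fix $j_0$ so that $\hf$ has coefficients in $R^\circ$. Let $\bV=\rho_\hf\otimes\theta(\cyc)^{-1}$ be the self-dual twist of its Galois representation. It deforms $V$, and we use the same letter over any of the above rings. For an ordinary representation, the superscripts $+$ and $-$ denote the $G_{\Q_p}$-stable line and the unramified quotient.

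\subsection{Modular curves}
Regard $K$ as a plane over $\Q$. Let $G=\mathrm{PGL}(K)$, and let $T\subset G$ be the torus with $T(\Q)=K^\times/\Q^\times$. Every endomorphism of $K$ has the form
\[
x(z)=x_1z+x_2\bar z,\qquad \det x=\N x_1-\N x_2.
\]
Call $x\in G$ \emph{regular} if $\N x_1\N x_2\neq0$, and put $\nu(x)=\N x_1/\det x$. Over $\Q$ or any completion, $T\times T$ acts freely on the regular elements. By Hilbert 90, $\nu$ identifies the orbits with the numbers $\nu\neq0,1$ for which $1-\nu^{-1}$ is a norm.

Let $\mathcal{H}$ be the hyperbolic plane of conformal structures on $K\otimes\mathbb{R}$, and $C\subset\mathcal{H}$ the geodesic stabilised by $T(\mathbb{R})$, with a fixed orientation. Put $\cK_v=\mathrm{PGL}(\cO_K\otimes\Z_v)$. At $p$ we use the basis $(1,\sqrt D)$, and for $m\geq1$ we set
\[
\cK(m)=\{\sm abcd\in\cK_p: c\equiv0,\ a^{p-1}\equiv d^{p-1}\bmod p^m\},\qquad \langle d\rangle=\sm d001,\qquad W_m=\sm01{p^m}0,
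\]
where $d$ runs over $\Delta_m=(1+p\Z_p)/(1+p^m\Z_p)$. For a neat open compact $U\subset G(\A_f^p)$, let
\[
Y_m=G(\Q)^+\backslash\mathcal{H}\times G(\A_f)/U\cK(m).
\]
A bi-invariant function $\Phi$ acts on chains by $[z,g]\Phi=\sum_h\Phi(h)[z,gh]$, summing over cosets of the level, and dually on cohomology. The operator $U_p$ is the double coset of $\sm100p$. We write $(\,,)$ for the intersection pairing.

\subsection{Measure-valued modular symbols}\label{sec:symbols}
Let $\XX=\cO_{K_p}^\times/\mu_{p-1}$. An element $g\in\cK_p$ acts on $\XX$ by $v\mapsto g(v)/d$, where $d\in1+p\Z_p$ satisfies $d^2\equiv\det g$ modulo $\mu_{p-1}$. This identifies $\XX$ with $\varprojlim\cK_p/\cK(m)$. By Shapiro's lemma, an element $\mu=(\mu_m)$ of $\varprojlim\h^1_c(Y_m,\oo)$ is an equivariant collection of modular symbols $\mu(g)\{r\to r'\}$, indexed by $g\in G(\A_f^p)/U$, with values in measures on $\XX$.

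For a cycle $c$ on $Y_m$ with coefficients in $A_k$, and $m>k$, define
\[
\Theta_c(\mu)=\sum_{d\in\Delta_m}\theta(d)\,\mu_m(c\langle d\rangle)\in A_k.
\]
Let $\Lambda=\oo[[1+p\Z_p]]$ act through the diamond operators so that $\Theta_c$ is linear with respect to $\theta:\Lambda\to A_k$. Let $\mathfrak{i}$ be its augmentation ideal.

Let $\TT$ be the polynomial algebra over $\Lambda$ on $U_p$ and the good Hecke operators $\bT_v$. Here $\bT_n$ acts as the usual $T_n$ multiplied by the group-like element of $\Lambda$ given by $n$, so it specialises to $\theta(n)T_n$. With this normalisation $\TT$ acts as on $\Lambda$-adic forms, with $\theta$ corresponding to the weight $2+2s$. Indeed, a form on $G$ on which the $\langle d\rangle$ act by a finite order character becomes, after twisting by that character, a classical form whose nebentypus is its square.

Let $\bM$ be the localisation of $\varprojlim\h^1_c(Y_m,\oo)$ at the maximal ideal $\fm$ of $f$. This ideal is ordinary and non-Eisenstein. We use the following standard facts from Hida theory \cite{Hid86,Oht95}.
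\begin{itemize}
\item[(H1)] $\bM$ is finite free over $\Lambda$, and $\bM/\mathfrak{i}\bM=\h^1_c(Y_1,\oo)_\fm$. On the generalised $f$-eigenspace of $\bM\otimes_\Lambda R$, the algebra $\TT$ acts through the eigenvalues of $\hf$. The last statement also holds for the module $\bS(N)$ of ordinary $\Lambda$-adic cusp forms of tame level $\Gamma_1(N)$.
\item[(H2)] Poincar\'e duality gives a perfect pairing $[\,,]$ on $\Hom_\Lambda(\bM,\Lambda)$, for which $\TT$ is self-adjoint. For classes $c,c'$ in the $\fm$-part of homology it satisfies
\[
[\Theta_c,\Theta_{c'}]=\sum_{d\in\Delta_m}\theta(d)\,\big(c\,U_p^{-m}\langle d\rangle W_m,\ c'\big).
\]
\end{itemize}

Let $\Pi$ be the union, over all $U$, of the $f$-isotypic parts of $\h^1_c(Y_1,L)$. Complex conjugation splits it as $\Pi^+\oplus\Pi^-$. Each summand is the prime-to-$p$ finite part $\pi$ of the automorphic representation of $f$. The reduction $[\,,]_0$ of the pairing modulo $\mathfrak{i}$ is, up to sign, the Poincar\'e pairing on the dual of $\Pi^U$. It pairs opposite signs perfectly.

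\section{$p$-adic integration and non-vanishing}

\subsection{The Stark--Heegner functional}
We first extend $P_\chi$ to all vectors of $\Pi$. Let $\bM^0\subset\bM$ be the submodule of symbols all of whose measures have total mass zero. Let $\chi$ be a ring class character trivial on $U_T=U\cap T(\A_f^p)$, and let $\gamma_U$ be the generator of $T(\Q)^+\cap U$ that moves $C$ forwards. For $\mu\in\bM^0$, define
\begin{equation}\label{eq:functional}
\cP_\chi(\mu)=\mathrm{vol}(U_T)\sum_{t\in T(\Q)^+\backslash T(\A_f^p)/U_T}\chi(t)^{-1}\int_\XX\log v\ d\mu(t)\{r\to\gamma_Ur\}(v)\ \in K_p\otimes L.
\end{equation}

\begin{lemma}\label{lem:functional}
\begin{itemize}
\item[(i)] Formula \eqref{eq:functional} induces a linear map $\cP_\chi:\Pi\to K_p\otimes L$ with $\cP_\chi(t\mu)=\chi(t)\cP_\chi(\mu)$ for $t\in T(\A_f^p)$.
\item[(ii)] It vanishes on one of $\Pi^\pm$, the sign being opposite for opposite parities. Its image has dimension at most one.
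\item[(iii)] For any RM point, $\log_EP_\chi$ lies in $\cP_\chi(\Pi^w)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Translating $v$ by an element of $T(\Q)$ or of $1+p\Z_p$ changes $\log v$ by a constant, and constants integrate to zero. So \eqref{eq:functional} is independent of $r$, of the representatives $t$, and of $U$. For the same reason it is equivariant and kills $\mathfrak{i}\bM^0$, which contains $\mathfrak{i}^2\bM$. The total mass of $\mu$ is a weight two symbol of level prime to $p$, and $f$ is new at $p$. Hence the generalised $f$-eigenspace of $(\bM/\mathfrak{i}^2\bM)[1/p]$ lies in the image of $\bM^0[1/p]$, and $\cP_\chi$ factors through its quotient $\Pi^U$.

(ii) Complex conjugation is induced by $\sqrt D\in T(\Q)$, which fixes $C$ pointwise. It therefore multiplies $\cP_\chi$ by $\chi_\infty(\sqrt D)$. The second claim is the multiplicity one theorem $\dim\Hom_{T(\A_f^p)}(\pi,\chi)\leq1$ of \cite{Wal85}.

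(iii) By \cite[\S2.3]{BD09}, for an RM point $\tau$ we have
\[
\log_EP_\tau=\int\log(x-\tau y)\,d\mu_*\{r\to\gamma_\tau r\}(x,y).
\]
The integral is over primitive vectors of $\Z_p^2$, and $\mu_*$ is the lift of the symbol of $f$ to its Hida family. The map $(x,y)\mapsto x-\tau y$ carries $(\Z^2\supset\Z\oplus M\Z)$ to $\mathcal{L}_\tau$, and we may correct its orientation by multiplying by $\sqrt D$. Transport $\mu_*$ along this map. As an idele $t$ multiplies lattices by its ideal, \eqref{eq:functional} becomes a non-zero rational multiple of $\log_EP_\chi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
Suppose that $\Tr\log_EP_\tau=0$ for all RM points, and hence for all $\tau\in K\smallsetminus\Q$. We derive a contradiction from a family of closed geodesics that all involve the same modular symbol.

Let $c$ be the product of $M$ and a large prime that splits in $K$. There is a ring homomorphism $\cO_K\to\Z/c$; let $a$ and $d$ be integers lifting the images of $u$ and $u^{-1}$. Then
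\[
ad\equiv1,\qquad a+d\equiv\Tr u,\qquad 2(a-d)\not\equiv0\pmod c.
\]
Let $m$ be congruent to $1$ modulo the order of $u$ in $(\cO_K/c)^\times$. There is a matrix in $\Gamma_0(M)$ with first column $\binom ac$ and trace $\Tr u^m$. It sends $\infty$ to $a/c$, and its fixed points are the conjugates $(a-u^{\pm m})/c$. By our supposition, the locally analytic function
\[
y\longmapsto I\Big(\frac{a-y}c;\infty,\frac ac\Big)+I\Big(\frac{a-y^{-1}}c;\infty,\frac ac\Big)
\]
vanishes at all these $y=u^m$, which accumulate $p$-adically at $u$. Its differential is rigid analytic on the connected $p$-adic upper half-plane, so it vanishes identically.

Let $\mu_a$ be the pushforward of $\mu_f\{\infty\to a/c\}$ under $x\mapsto a-cx$, and define $\mu_d$ likewise. Taking annular residues gives $\mu_a+\iota_*\mu_a=0$, where $\iota(y)=y^{-1}$. Now $\gamma=\sm a*cd\in\Gamma_0(M)$ carries $\{-d/c\to\infty\}$ to $\{\infty\to a/c\}$, and $a-c\gamma(x)=(cx+d)^{-1}$. Together with the symmetry $x\mapsto-x$, this gives $\iota_*\mu_a=-w\mu_d$. Hence $\mu_a=w\mu_d$.

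Let $\mu'$ be the translate of the symbol $\mu_f$ by $x\mapsto x-a/c$, minus $w$ times its translate by $x\mapsto x-d/c$. It is equivariant for the principal congruence subgroup $\Gamma'$ of level $c^2$ in $\mathrm{SL}_2(\Z[1/p])$, and we have shown that $\mu'\{\infty\to0\}=0$. The elements $\gamma\in\Gamma'$ with $\mu'\{\infty\to\gamma\infty\}=0$ therefore form a subgroup containing the stabilisers of both $\infty$ and $0$. By Vaserstein's theorem \cite{Vas72,Lie81}, the upper and lower unipotent matrices with entries in a non-zero ideal of $\Z[1/p]$ generate a subgroup of finite index in $\mathrm{SL}_2(\Z[1/p])$.

Evaluate the measures on $\Z_p$. We find that a cuspidal harmonic differential, whose holomorphic part is a non-zero multiple of $\big(f(z+a/c)-wf(z+d/c)\big)dz$, has no periods on a finite index subgroup of $\mathrm{SL}_2(\Z)$. It is therefore zero. Its first Fourier coefficient gives $\exp(2\pi i(a-d)/c)=w$, contradicting $2(a-d)\not\equiv0\bmod c$. \qed

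\medskip
Fourier inversion on $\mathrm{Pic}^+(\cO_\tau)$ and Lemma \ref{lem:functional} give the form we shall use.

\begin{corollary}\label{cor:nonvanishing}
There is a ring class character $\chi$ of each parity with $\cP_\chi^+\neq0$.
\end{corollary}

\section{Ordinary deformations of theta series}\label{sec:deform}

\subsection{The theta series}\label{sec:theta}
Call a pair $(\chi_1,\chi_2)$ of ring class characters \emph{admissible} if they have opposite parity, $\cP_{\chi_1}\neq0$ and $\cP_{\chi_2}^+\neq0$. Fix such a pair. A prime on a character denotes its Galois conjugate.

By Tate's lifting theorem \cite[\S6]{Ser77}, there is a finite order character $\psi_1$ of $K$, unramified at $p$, with $\psi_1/\psi_1'=\chi_1/\chi_2$. Putting $\psi_2=\chi_1/\psi_1$, we have
\[
\psi_1\psi_2=\chi_1,\qquad \psi_1'\psi_2=\chi_2.
\]
Both $\psi_i/\psi_i'$ are totally odd. So each $\psi_i$ has mixed signature, and $\Ind\psi_i$ comes from a weight one cusp form. The two determinants are mutually inverse.

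Fix a finite set $S\not\ni p$ of primes containing those that divide $MD$ or the conductors of the $\psi_i$. We take it so large that $\cP_{\chi_1}$ and $\cP^+_{\chi_2}$ are non-zero on vectors spherical outside $S$. Put $\Sigma=S\cup\{p\}$.

Let $\Fr\in G_{\Q_p}$ be a Frobenius element. Choose square roots $\alpha_i$ of $\psi_i(\Fr^2)$ with $\alpha_1\alpha_2=a_p$. Give $\Ind\psi_i$ a basis $e,e'$ on which $G_K$ acts by $\psi_i,\psi_i'$ and $\Fr$ acts by $\alpha_i\sm0110$. Then
\[
W:=\Ind\psi_1\otimes\Ind\psi_2=W^{(1)}\oplus W^{(2)},\qquad W^{(i)}\cong\Ind\chi_i,
\]
where $W^{(i)}$ has the basis $w_i^\pm$ given by
\[
w_1^\pm=e\otimes e\pm e'\otimes e',\qquad w_2^\pm=e\otimes e'\pm e'\otimes e.
\]
These four vectors are orthogonal for the invariant symmetric form on $W$, and $\Fr$ acts on $w_i^\pm$ by $\pm a_p$. Put $w_0=(e+e')\otimes(e+e')=w_1^++w_2^+$.

\subsection{Auxiliary primes}\label{sec:primes}
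Let $F\supset K(\mu_{p^\infty})$ be the field cut out by $V$ and $W$. By Serre's open image theorem, $\mathrm{Gal}(F/K)$ contains a central element of $\mathrm{Gal}(F/\Q)$ that acts trivially on $W$ and by a scalar of infinite order on $V$. For a $\Sigma$-unit $x$ of $K$, let $c_x:G_K\to\Z_p(1)$ be a Kummer cocycle. We fix a basis of $\Z_p(1)$.

\begin{lemma}
There is $\sigma_0\in G_{\Q,\Sigma}$, non-trivial on $K$, with $\cyc(\sigma_0)=-1$, $\Tr(\sigma_0|V)\neq0$ and $c_u(\sigma_0^2)\neq0$.
\end{lemma}

\begin{proof}
We have $K\cap\Q(\mu_{p^\infty})=\Q$, and $G_{K(\mu_{p^\infty})}$ has open image in $\mathrm{SL}_2(\Z_p)$. So some $\sigma$ satisfies all the conditions but the last. For $\tau\in G_F$ we have $c_u((\sigma\tau)^2)=c_u(\sigma^2)+2c_u(\tau)$, since $\sigma$ inverts both $u$ and $\mu_{p^\infty}$. The central element shows that $\h^1(\mathrm{Gal}(F/K),\Q_p(1))=0$, so $c_u$ is non-zero on $G_F$. A suitable $\sigma\tau$ therefore works.
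\end{proof}

Let $\tau_1,\dots,\tau_\ell$ be any commutators of elements of $G_F$; they are needed only for Theorem \ref{thm:B}. Put $\sigma_i=\sigma_0\tau_i$. Then $c_x(\sigma_i^2)=c_x(\sigma_0^2)$ for all $\Sigma$-units $x$.

For each $k$, choose distinct large primes $q_0,\dots,q_\ell$ with Frobenius elements $\sigma_{i,k}$ that tend to $\sigma_i$ in $G_{\Q,\Sigma}$ as $k\to\infty$. Put $Q=\prod q_i$. We take the approximation so close that each $q_i$ is inert in $K$, that $q_i\equiv-1\bmod p^k$, and that the $p^k$-th power residue symbol
\[
\varrho_i:\cO_{K_{q_i}}^\times\to\Z/p^k
\]
sends each $\Sigma$-unit $x$ to $c_x(\sigma_0^2)$. Since $p\nmid q_i-1$, it kills $\Z_{q_i}^\times$.

The following homomorphisms on $\widehat\cO_K^\times$, with values in $\oo/p^k$, vanish on $\cO_K^\times$ and on $\widehat\Z^\times$:
\[
p^{j_1}\big(c_u(\sigma_0^2)\log(v_p/\bar v_p)-\log(u/\bar u)\varrho_0(v_{q_0})\big),\qquad \varrho_i(v_{q_i})-\varrho_0(v_{q_0})\quad(1\leq i\leq\ell).
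\]
Here $j_1$ is a constant fixed in Lemma \ref{lem:ordinary}. Composing with the $h$-th power map, where $h$ is the class number of $K$, gives homomorphisms
\[
\lambda_0,\lambda_1,\dots,\lambda_\ell:\A_K^\times/K^\times\A_\Q^\times\to\oo/p^k,
\]
unramified outside $pQ$. They have two properties:
\begin{itemize}
\item on $K_p^\times$ we have $\lambda_0(v)=b\log(v/\bar v)$, where $b=hp^{j_1}c_u(\sigma_0^2)$ is non-zero and independent of $k$;
\item for $i\geq1$, the map $\lambda_i$ vanishes on $K_v^\times$ for all $v$ above $\Sigma$, because $\varrho_i-\varrho_0$ kills the $\Sigma$-units.
\end{itemize}
Define characters with values in $A_k^\times$ by
\[
\xi=1+\sum_i\eps_i\lambda_i,\qquad \widetilde\psi_j=\psi_j\xi^{1/2}.
\]
Thus $\widetilde\psi_1\widetilde\psi_2=\chi_1\xi$ and $\widetilde\psi_1'\widetilde\psi_2=\chi_2$. We keep the same matrix for $\Fr$ on $\Ind\widetilde\psi_j$, which is possible since $\xi(\Fr^2)=1$.

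\subsection{The ordinary correction}

\begin{lemma}\label{lem:ordinary}
For $j=1,2$ and $j_1$ large, there is a cocycle $X_j$ of $G_{\Q,\Sigma}$, independent of $k$ and valued in the integral antidiagonal matrices of $\mathrm{ad}(\Ind\psi_j)$, such that
\[
\rho_j=(1+\eps_0X_j)\Ind\widetilde\psi_j
\]
is ordinary at $p$, with $\rho_j^+$ spanned by $e+e'$. The restriction of $\rho_j$ to $G_{\Q_p}$ is the reduction of a representation over $R^\circ$ that does not depend on $k$.
\end{lemma}

\begin{proof}
The antidiagonal matrices form the representation $\Ind\phi$, where $\phi=\psi_j/\psi_j'$. As $\phi$ is totally odd, it does not occur in the units of the field it cuts out. It is trivial on $G_{K_p}$. By class field theory, restriction
\[
\h^1(G_{K,\Sigma},L(\phi))\to\Hom(\cO_{K_p}^\times,L)
\]
is surjective. Put $\lambda(v)=b\log(v/\bar v)$. By Shapiro's lemma we can choose $X_j$ whose upper right entry on $G_{K_p}$ is $\upsilon-\lambda/2$, with $\upsilon$ unramified. Conjugating by $\Fr$ shows that its lower left entry is $\upsilon+\lambda/2$. On $G_{K_p}$ the total deformation is therefore $\eps_0$ times
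\[
\begin{pmatrix}\lambda/2&\upsilon-\lambda/2\\ \upsilon+\lambda/2&-\lambda/2\end{pmatrix},
\]
which acts by $\upsilon$ on $e+e'$ and by $-\upsilon$ on the quotient.

The failure of $G_{\Q_p}$ to preserve the line through $e+e'$ is now a cocycle of the group $\mathrm{Gal}(K_p/\Q_p)$, of order two. We remove it by adding to $X_j$ the coboundary of a multiple of $\sm01{-1}0$. Finally we choose $j_1$ to clear denominators.
\end{proof}

We use the ordinary $R=\TT$ theorem (\cite[Thm.~3.3]{Wil95}, \cite{TW95}, \cite[Thm.~1.1]{Dia96}) in its $\Lambda$-adic form. This follows from the weight two form by Nakayama's lemma, since the Hecke algebra is free over $\Lambda$.

\begin{theorem}[Wiles, Taylor--Wiles, Diamond]\label{thm:RT}
Let $\bar\rho$ be modular, ordinary and $p$-distinguished, and absolutely irreducible on $G_{\Q(\mu_p)}$. Let $S'\not\ni p$ be a finite set of primes. Every ordinary deformation of $\bar\rho$ to an Artinian ring $A$, unramified outside $S'\cup\{p\}$, is attached to a normalised eigenform in $\bS(N)\otimes_\Lambda A$ with $U_v=0$ for $v\in S'$. Here $N$ is supported on $S'$, and its exponent at $v$ is bounded in terms of $\bar\rho|_{G_{\Q_v}}$.
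\end{theorem}

This applies to $\rho_j$. The residual representation is absolutely irreducible because $\phi$ is totally odd. It remains so over $\Q(\mu_p)$ because it is unramified at $p$. It is $p$-distinguished because $\alpha_j\not\equiv-\alpha_j$.

We obtain ordinary eigenforms $g_1,g_2$ over $A_k$, of weight one, with mutually inverse tame characters. Their coefficients vanish at indices not prime to $SQ$, and the $S$-part of their level is bounded independently of $k$. Put $a_n(\widetilde\psi_j)=\sum_{\N\mathfrak{n}=n}\widetilde\psi_j(\mathfrak{n})$.

\begin{lemma}\label{lem:invisible}
If $n_1,n_2$ are prime to $SpQ$ and $\eta_K(n_1)=\eta_K(n_2)$, then
\[
a_{n_1}(g_1)\,a_{n_2}(g_2)=a_{n_1}(\widetilde\psi_1)\,a_{n_2}(\widetilde\psi_2).
\]
\end{lemma}

\begin{proof}
The correction $X_j$ changes neither the determinant nor the trace on $G_K$. Outside $G_K$ the trace of $\rho_j$ lies in $\eps_0A_k$. So the coefficients of $g_j$ and $\widetilde\psi_j$ agree at powers of split primes and at even powers of inert primes. At odd powers of inert primes, those of $g_j$ lie in $\eps_0A_k$ and those of $\widetilde\psi_j$ vanish. Since $\eps_0^2=0$, multiplicativity gives $a_n(g_j)=a_n(\widetilde\psi_j)$ when $\eta_K(n)=1$. When $\eta_K(n_1)=\eta_K(n_2)=-1$, both products vanish.
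\end{proof}

\section{Geodesics and the triple product}\label{sec:geodesics}

In this section we compute the leading term of the triple product $p$-adic $L$-function of $(\hf,g_1,g_2)$ for suitable test vectors. All the choices at $S$ are independent of $k$.

\subsection{The test function}

\begin{lemma}\label{lem:test}
There is a neat level $U$, maximal outside $S$ and with $\chi_1,\chi_2$ trivial on $U_T$, and an integer-valued bi-invariant function $\Phi_S$ on $G(\Q_S)$, compactly supported in the regular set, such that
\[
P:=[\cP_{\chi_1}\circ\Phi_S,\ \cP^+_{\chi_2}]_0\in K_p\otimes L
\]
is non-zero. This element spans the image of $\cP_{\chi_1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:functional}, $\cP_{\chi_1}$ is a fixed element of $K_p\otimes L$ times a toric functional on $\pi$, and $\cP_{\chi_2}^+$ is a toric functional on the copy of $\pi$ of opposite sign. Both functionals factor over the primes. So $P$ is a generator of the image of $\cP_{\chi_1}$ times a product of local distributions
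\[
J_v(\Phi_v)=\sum_\varphi l_1(\pi_v(\Phi_v)\varphi)\,l_2(\varphi^\vee),\qquad v\in S.
\]
Here $\varphi$ and $\varphi^\vee$ run over dual bases, and $l_1,l_2$ are non-zero toric functionals. Since $\pi_v$ is irreducible, $J_v\neq0$. It suffices to show that $J_v$ is given by a locally integrable function, since the regular set is open and its complement has measure zero.

We may work over $\mathbb{C}$. As $\pi_v$ is tempered, each $l_i$ is given by integrating a matrix coefficient over $T(\Q_v)$ against $\chi_i^{-1}$ \cite{Wal85}. So, for suitable vectors $\varphi_1,\varphi_2$,
\[
J_v(\Phi_v)=\int_T\int_T\int_G\Phi_v(x)\,\langle\pi_v(t_1xt_2^{-1})\varphi_2,\varphi_1\rangle\,\chi_1(t_1)^{-1}\chi_2(t_2)^{-1}\,dx\,dt_2\,dt_1.
\]
The matrix coefficient is bounded by a multiple of Harish-Chandra's function $\Xi$. We have $\int_{\cK_v}\Xi(gxg')\,dx=\Xi(g)\Xi(g')$, and $\Xi$ is integrable on $T(\Q_v)$. The triple integral therefore converges absolutely, and Fubini's theorem gives the claim.
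\end{proof}

\subsection{An intersection formula}\label{sec:intersection}
Fix $m>k$. For $q\mid Q$, let $g_q\in G(\Q_q)$ carry $\cO_{K_q}$ to $\Z_q+q\cO_{K_q}$, and put $g_Q=\prod g_q$. Define cycles on $Y_m$ by
\[
z_1=\sum_t(\chi_1\xi)(t)^{-1}[C,tg_Q],\qquad z_2=\sum_t\chi_2(t)^{-1}[C,t].
\]
In each sum $t$ runs over $T(\Q)^+\backslash T(\A_f)$ modulo the stabiliser of the relevant coset of $U\cK(m)$, and $[C,\cdot]$ is the resulting closed geodesic. Write $n^S$ for the prime-to-$S$ part of an integer $n$.

\begin{proposition}\label{prop:intersection}
There are a locally constant, compactly supported function $\beta$ on $\prod_{v\in S}(\Q_v\smallsetminus\{0,1\})$ and a positive integer $n_0$ supported on $S$ with the following property. Let $n$ be prime to $SpQ$, let $j\geq0$, and put $n'=nn_0Qp^{m+j}$. Then
\[
\sum_{d\in\Delta_m}\theta(d)\big(z_1\Phi_S\bT_nU_p^j\langle d\rangle W_m,\,z_2\big)=\pm2\,\theta\Big(\frac{4D}{n_0Q}\Big)\sum_{n_1+n_2=n'}\beta\Big(\frac{n_1}{n'}\Big)\theta(n_1)\,a_{n_1^S}(g_1)\,a_{n_2^S}(g_2),
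\]
where $n_1,n_2$ are positive integers prime to $pQ$. The sign, the integer $n_0$, and bounds for the support and level of $\beta$ are independent of $k$.
\end{proposition}

\begin{proof}
Write the operator on the left as $\theta(n)\Phi$, where $\Phi=\prod\Phi_v$. For regular $x$ put $\Psi(x)=\widetilde\psi_1(x_1)\widetilde\psi_2(x_2)$. This is trivial on rational points, and
\[
\Psi(t_1^{-1}xt_2)=(\chi_1\xi)(t_1)^{-1}\chi_2(t_2)^{-1}\Psi(x).
\]
Unfolding the intersection number gives
\[
(z_1\Phi,z_2)=\sum_{x\in T(\Q)^+\backslash G(\Q)^+/T(\Q)^+}(C\cdot xC)\sum_{t_1,t_2}\Phi(g_Q^{-1}t_1^{-1}xt_2)\,(\chi_1\xi)(t_1)^{-1}\chi_2(t_2)^{-1},
\]
where $t_1,t_2$ run over $T(\A_f)$ modulo the two stabilisers. Only regular $x$ contribute, by the choice of $\Phi_S$.

The geodesics $C$ and $xC$ cross exactly when $0<\nu(x)<1$. Up to a fixed sign, the crossing number is then the sign of $x_1x_2$ at a real place. Since the $\psi_i$ have mixed signature, this is $\pm\Psi_\infty(x)$. Each such value of $\nu$ that occurs is taken on exactly two double cosets. Hence
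\[
(z_1\Phi,z_2)=\pm2\sum_\nu\prod_vO_v(\nu),\qquad O_v(\nu)=\sum_{t_1,t_2}\Phi_v(g_{Q,v}^{-1}t_1^{-1}xt_2)\,\Psi_v(t_1^{-1}xt_2),
\]
where $\nu(x)=\nu$. Put $O_v(\nu)=0$ if $1-\nu^{-1}$ is not a norm at $v$. By the Hasse norm theorem, we may then sum over all rational $\nu\in(0,1)$.

Put $\beta=\prod_{v\in S}O_v$. It is locally constant with compact support, uniformly in $k$, because $\xi$ is unramified at $S$. Choose $n_0$ so that $n_0\nu$ is integral on this support, and put $n_1=n'\nu$ and $n_2=n'(1-\nu)$. We compute the other factors.

\emph{Primes $v\nmid SpQ$.} Here $\Phi_v$ is the characteristic function of the elements that have an integral representative with determinant of valuation $\ord_vn$. Sending $(t_1,t_2)$ to the ideals generated by the components $x_1,x_2$ of that representative gives a bijection onto the pairs of integral ideals whose norms have valuations $\ord_vn_1$ and $\ord_vn_2$. So $O_v$ is the $v$-factor of $a_{n_1^S}(\widetilde\psi_1)a_{n_2^S}(\widetilde\psi_2)$, and it vanishes unless $n_1$ is $v$-integral.

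\emph{The prime $p$.} The support of $\Phi_p$ consists of the elements represented by a matrix $x\equiv\sm0y00\bmod p^m$, with $y$ a unit and $\ord_p\det x=m+j$. For these, $x_1\equiv y/(2\sqrt D)$ and $x_2\equiv\bar x_1$. Therefore
\[
\Phi_p(x)=\theta(4Dp^{m+j}\nu(x)),\qquad \Psi_p(x)=\xi_p^{1/2}(x_1\bar x_1)=1,\qquad \ord_p\nu(x)=-m-j.
\]
Conversely, if $\ord_p\nu(x)=-m-j$, then a primitive representative of $x$ has rank one modulo $p^m$. The group $T(\Q_p)/(T\cap\cK(m))$ permutes the lines modulo $p^m$ simply transitively. So exactly one pair $(t_1,t_2)$ moves both the image and the kernel to the line through $1$. Thus $O_p=\theta(4Dp^{m+j}\nu)$ if $n_1$ is a unit at $p$, and $O_p=0$ otherwise.

\emph{Primes $q\mid Q$.} The condition is that $x\cO_{K_q}=\Z_q+q\cO_{K_q}$, up to a scalar. It forces $x_1$ and $x_2$ to be units with $x_2\equiv\bar x_1\bmod q$, so $\Psi_q(x)=1$ and $\ord_q\nu=-1$. The elements $t_1$ permute the sublattices of index $q$ simply transitively. Thus $O_q=1$ if $n_1$ is a unit at $q$, and $O_q=0$ otherwise.

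This proves the formula with $\widetilde\psi_j$ in place of $g_j$. Now let $n_1,n_2$ be prime to $pQ$ with $\beta(n_1/n')\neq0$. Then $-n_2/n_1$ is a local norm at $S$, at $pQ$ and at infinity. The product formula gives $\eta_K(n_1^S)=\eta_K(n_2^S)$, and Lemma \ref{lem:invisible} completes the proof.
\end{proof}

\subsection{The leading term}
The function
\[
(n_1,n_2)\mapsto\beta\big(n_1/(n_1+n_2)\big)\,\mathbf{1}_{n_0\Z_S^\times}(n_1+n_2)
\]
on $(\Q_S^\times)^2$ is locally constant, compactly supported, and invariant under scaling by $\Z_S^\times$. We expand it in characters on each set $d_1\Z_S^\times\times d_2\Z_S^\times$, having multiplied $\Phi_S$ by a fixed integer to clear denominators. This shows that the sum in Proposition \ref{prop:intersection} is the $n'$-th coefficient of a finite sum
\begin{equation}\label{eq:G}
\cG=\sum_\iota c_\iota\ d^s\big(G_{1,\iota}^{[p]}\big)\cdot G_{2,\iota},\qquad G_{1,\iota}=V_{d_1}(g_1\otimes\eta),\quad G_{2,\iota}=V_{d_2}(g_2\otimes\eta^{-1}).
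\end{equation}
Here $c_\iota\in A_k$, and $\iota=(d_1,d_2,\eta)$ runs over a set independent of $k$, with $\eta$ a Dirichlet character of conductor supported on $S$. The operator $V_d$ is $g(z)\mapsto g(dz)$. A superscript $[\,\cdot\,]$ removes the coefficients whose index is divisible by one of the indicated primes, and $d^s$ multiplies the $n$-th coefficient by $\theta(n)$.

Let $N$ be a common tame level, supported on $SQ$, for these forms.

\begin{proposition}\label{prop:leading}
There is a functional $\vartheta:\bS(N)\to A_k$, equivariant for the Hecke operators away from $N$ with the eigenvalues of $\hf$, such that
\[
\vartheta(\eord\cG)=C_k\,s\,\big(sP^+-b\eps_0P^-\big)\quad\text{in }A_k.
\]
The constants $C_k\in L$ make the right side integral and converge to a non-zero limit.
\end{proposition}

\begin{proof}
For a form $g$ put $g'=(U_{n_0Q}g)^{[SQ]}$. If $g$ has tame level $N$, then $g'$ has tame level $N_1Q^a$ for some $a\geq2$, where $N_1$ is supported on $S$ and independent of $k$.

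By (H1), there is $\fe\in\TT$ that acts on both $\bM\otimes R$ and $\bS(N_1)_\fm\otimes R$ as a non-zero constant times the projector to the generalised $f$-eigenspace. It is independent of $k$, and we may assume that it involves no $\bT_q$ with $q\mid Q$. As in Lemma \ref{lem:functional}, $\fe\bM\subset\bM^0$.

Let $\Tr_Q$ be the trace to level $N_1$, divided by the index of $\Gamma_1(Q^a)$ in $\Gamma_0(Q^2)$. This index is prime to $p$, because each $q_i\equiv-1\bmod p$. Define
\[
\vartheta(g)=a_1\big(\fe^2\Tr_Q(g'_\fm)\big),
\]
where the subscript denotes the $\fm$-component. This is integral and equivariant.

Proposition \ref{prop:intersection} computes $a_1(\bT U_p^m\cG')$ for every $\bT\in\TT$ not involving the primes of $Q$. Projecting to $\fm$ and using (H2), we obtain
\[
a_1(\bT\cG'_\fm)=c\,[\Theta_{z_1}\circ\Phi_S\bT,\ \Theta_{z_2}],\qquad c\equiv\pm\tfrac12\bmod\fa.
\]
On $\fe(\bM\otimes A_k)$ the operator $\bT$ acts by its eigenvalue on $\hf$. Comparing $q$-expansions gives
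\begin{equation}\label{eq:eigen}
\fe^2\cG'_\fm=c\,[\Theta_{z_1}\circ\Phi_S\fe,\ \Theta_{z_2}\circ\fe]\cdot\hf^{[SQ]}.
\end{equation}

We now expand the two functionals. In terms of measures,
\[
\Theta_{z_1}(\mu)=\sum_t(\chi_1\xi)(t)^{-1}\int_\XX\xi_p(v)^{-1}\theta(\N v)\,d\mu(tg_Q)\{r\to\gamma r\}(v),
\]
with $t$ and $\gamma$ as in \eqref{eq:functional} for the level $g_QUg_Q^{-1}$. Modulo $\fa^2$ we have
\[
\xi_p(v)^{-1}\theta(\N v)\equiv1+s(\log v)^+-b\eps_0(\log v)^-.
\]
For $\mu\in\bM^0$ the constant term integrates to zero, so $\xi(t)$ contributes nothing modulo $\fa^2$. The sum of the $q+1$ translates of $g_q$ by $T(\Z_q)$ is the operator $T_q$. Normalising $\mathrm{vol}(U_T)=1$, we get, for $\mu\in\bM^0$,
\[
\Theta_{z_1}(\mu)\equiv\big(s\cP_{\chi_1}^+-b\eps_0\cP_{\chi_1}^-\big)(T_Q\mu),\qquad \Theta_{z_2}(\mu)\equiv s\cP_{\chi_2}^+(\mu)\pmod{\fa^2}.
\]
Since $\fa^3=0$, the bracket in \eqref{eq:eigen} is a fixed non-zero constant times $a_Q\,s(sP^+-b\eps_0P^-)$.

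It remains to find $\Tr_Q\hf^{[SQ]}$ modulo $\fa$. We have $f^{[q]}=f-a_qV_qf+qV_{q^2}f$. Its trace from $\Gamma_0(q^2)$ is $f$ times
\[
q(q+1)-a_q^2+q^{-1}(a_q^2-q-1)=(1-q^{-1})\big((q+1)^2-a_q^2\big).
\]
So $C_k$ is a fixed non-zero constant times $\prod_{q\mid Q}a_q(1-q^{-1})((q+1)^2-a_q^2)$. As $k\to\infty$, each factor tends to $-2\Tr(\sigma_0|V)^3\neq0$.
\end{proof}

\section{Global classes}\label{sec:global}

\subsection{Construction of the classes}
The maximal pro-$p$ quotient of $G_{\Q_p}$ is free on two generators; let $\gamma_1,\gamma_2\in G_{\Q_p}$ lift them. For scalar-valued functions on $G_{\Q_p}$, put
\[
a\wedge a'=a(\gamma_1)a'(\gamma_2)-a(\gamma_2)a'(\gamma_1).
\]
The \emph{balanced} submodule of $\bV\otimes\rho_1\otimes\rho_2$ is
\[
\cF=(\bV\otimes w_0)\oplus(\bV^+\otimes w_1^-)\oplus(\bV^+\otimes w_2^-).
\]
It is stable under $G_{\Q_p}$, which acts on its quotient $\bV^-\otimes w_0$ by a character $\widetilde\delta$. This character is trivial modulo $\fa$, since $\alpha_1\alpha_2=a_p$.

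Apply Proposition \ref{prop:integral} to each term of \eqref{eq:G} and add the results. We obtain cocycles $\kappa_k$ of $G_{\Q,\Sigma\cup Q}$ in $\bV\otimes\rho_1\otimes\rho_2$ over $A_k$. On $G_{\Q_p}$ they take values in $\cF$, and their projections $y_k$ to $\bV^-\otimes w_0$ satisfy $y_k\wedge(\widetilde\delta-1)=\vartheta(\eord\cG)$.

Modulo the $\eps_i$, the coefficient module $\bV\otimes W$ is unramified at each $q\mid Q$. The restriction of $\kappa_k$ to inertia at $q$ is then a homomorphism whose image is killed by $\mathrm{Frob}_q-q$. This operator tends to $\sigma_0+1$ modulo $s$. The eigenvalues of $\sigma_0$ on $W$ are $\pm1$. On $V$ they have product $-1$ and non-zero sum, so they are not $\pm1$. The limit operator is therefore invertible after inverting $p$. After multiplying by a power of $p$ independent of $k$, we may assume that $\kappa_k$ modulo the $\eps_i$ factors through $G_{\Q,\Sigma}$.

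The groups $G_{\Q_p}$ and $G_{\Q,\Sigma}$ have only finitely many cocycles in a given finite module. Passing to a subsequence and using Proposition \ref{prop:leading}, we obtain the following.

\begin{proposition}\label{prop:limit}
Along a subsequence, the $\kappa_k|_{G_{\Q_p}}$ converge to a cocycle $\kappa_p$ with values in $\cF$ over $R$. Modulo the $\eps_i$, the $\kappa_k$ converge to a cocycle $\kappa$ of $G_{\Q,\Sigma}$ in $\bV\otimes W$ over $L[s]/s^3$, extending the reduction of $\kappa_p$. The projection $y$ of $\kappa_p$ satisfies
\begin{equation}\label{eq:analytic side}
y\wedge(\widetilde\delta-1)=C\,s\,\big(sP^+-b\eps_0P^-\big),\qquad C\in L^\times.
\end{equation}
\end{proposition}

\subsection{Local cohomology of the Tate curve}
For the local computations we twist both $\bV$ and $W$ by the unramified character $\Fr\mapsto a_p$, which does not change their tensor product. In this subsection the coefficient ring is $L[s]/s^3$. There is a basis $v^\pm$ of $\bV$ with
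\[
\sigma v^+=\cyc\delta^{-1}(\sigma)\,v^+,\qquad \sigma v^-=\mathbf{q}(\sigma)v^++\delta(\sigma)v^-.
\]
Here $\delta=1+s\delta_1+s^2\delta_2$, and $\mathbf{q}$ reduces to the Kummer cocycle of $q_E$. For $a\in\h^1(\Q_p,L)$ and $x\in\h^1(\Q_p,L(1))$, write $a\cdot x=\inv(a\cup x)=-\inv(x\cup a)$.

Write a cocycle as $Z=zv^++yv^-$, with $z=\sum z_is^i$ and $y=\sum y_is^i$. Then $y$ is a cocycle for $\delta$, and
\begin{equation}\label{eq:cocycle}
dz+(\delta^{-1}-1)\cup z+\mathbf{q}\cup y=0.
\end{equation}
If $y_0=0$, then $z_0$ is a cocycle and $y_1$ is a homomorphism, and the coefficient of $s$ in \eqref{eq:cocycle} gives
\begin{equation}\label{eq:first order}
y_1\cdot q_E=-\delta_1\cdot z_0.
\end{equation}
For the coboundary $\partial v^-$ this says that $\delta_1\cdot q_E=0$, the relation of Greenberg and Stevens. On inertia $\delta_1=-\log\cyc$, so $\delta_1\neq0$. The linear forms $a\wedge\delta_1$ and $a\cdot q_E$ thus have the same kernel, and
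\begin{equation}\label{eq:c0}
a\wedge\delta_1=c_0\,(a\cdot q_E)\qquad\text{for all }a\in\h^1(\Q_p,L),
\end{equation}
for some $c_0\in L^\times$.

Let $\langle\,,\rangle$ be the symmetric local Tate pairing on $\h^1(\Q_p,\bV)$. If $y\equiv s^ja\bmod s^{j+1}$ with $j\geq1$, then expanding the cup product gives
\begin{equation}\label{eq:square}
\langle Z,Z\rangle\equiv-2s^j\,(a\cdot z_0)\pmod{s^{j+1}}.
\end{equation}

\begin{definition}
We say $Z$ is \emph{finite} if $y_0=0$ and $a\wedge y_1=c_0(a\cdot z_0)$ for all $a\in\h^1(\Q_p,L)$.
\end{definition}

Finite cocycles form a submodule, which contains the coboundaries by \eqref{eq:c0}. The condition depends only on the class of $Z$ modulo $s^2$.

\begin{lemma}\label{lem:finite}
Suppose that $\langle Z,Z\rangle=0$ and $y\wedge(\delta-1)\neq0$. Then every cocycle $Z'$ with $\langle Z,Z'\rangle=0$ is finite.
\end{lemma}

\begin{proof}
The constant term of \eqref{eq:cocycle} gives $y_0\cdot q_E=0$, so $y_0=c\delta_1$ for some $c\in L$. The cocycle $sZ-c\,\partial v^-$ has $v^-$-coordinate $s^2a$, where $a=y_1-c\delta_2$, and its $v^+$-coordinate reduces to $-cq_E$. It is isotropic, so \eqref{eq:square} gives $c\,(a\cdot q_E)=0$. On the other hand
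\[
y\wedge(\delta-1)=s^2\,a\wedge\delta_1=s^2c_0\,(a\cdot q_E)\neq0.
\]
Hence $c=0$. So $y_0=0$, and $y_1,\delta_1$ form a basis of $\h^1(\Q_p,L)$.

The identity $a\wedge y_1=c_0(a\cdot z_0)$ holds for $a=y_1$ by \eqref{eq:square}, and for $a=\delta_1$ by \eqref{eq:first order} and \eqref{eq:c0}. So $Z$ is finite. Its class is non-zero modulo $s$, because $\delta_1\cdot z_0\neq0$.

Since $\h^0(\Q_p,V)=\h^2(\Q_p,V)=0$, the module $\h^1(\Q_p,\bV)$ is free of rank two and the pairing on it is perfect. The isotropic class of $Z$ therefore generates its own orthogonal complement. So the class of $Z'$ is a multiple of that of $Z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
In this subsection we set $\eps_i=0$ for $i\geq1$ and write $\eps=\eps_0$. Write
\[
\kappa_p=(zv^++yv^-)\otimes w_0+m_1v^+\otimes w_1^-+m_2v^+\otimes w_2^-,
\]
and let $Z$ be the reduction of $zv^++yv^-$ modulo $\eps$.

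\begin{lemma}\label{lem:Zfinite}
The cocycle $Z$ is finite. Moreover, some class in $\h^1_f(\Q,V\otimes W^{(2)})$ has non-zero $w_2^+$-component at $p$.
\end{lemma}

\begin{proof}
By Corollary \ref{cor:nonvanishing}, there is an admissible pair $(\chi_1^*,\chi_2)$ with $\cP^+_{\chi_1^*}\neq0$. Let $\kappa^*$, $Z^*$ and $y^*$ be the objects attached to it. By \eqref{eq:analytic side}, $y^*\wedge(\delta-1)\neq0$ modulo $\eps$.

The $W^{(2)}$-components of $\kappa$ and $\kappa^*$ are global classes for the self-dual representation $\bV\otimes\Ind\chi_2$, whose local cohomology vanishes away from $p$. By global reciprocity, their restrictions at $p$ pair to zero with themselves and with each other. Their $w_2^-$-components lie in the isotropic line $\bV^+$, and their $w_2^+$-components are $Z$ and $Z^*$. So $\langle Z^*,Z^*\rangle=\langle Z^*,Z\rangle=0$, and both cocycles are finite by Lemma \ref{lem:finite}. The $W^{(2)}$-component of $\kappa^*$ modulo $s$ is the required Selmer class.
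\end{proof}

Let $x$ be the $W^{(1)}$-component of $\kappa$ modulo $s$. Since $y_0=0$, it takes values in $V^+\otimes W^{(1)}$ on $G_{\Q_p}$. Hence
\[
x\in\h^1_f(\Q,V\otimes W^{(1)})=\h^1_f(K,V\otimes\chi_1).
\]
The identification takes the coefficient of $e\otimes e$. So $\res_px$ is the image of $z_0+m_0\in\h^1(K_p,L(1))$, where $m_0$ is the reduction of $m_1$ modulo $\fa$. The class $z_0$ is invariant under $\mathrm{Gal}(K_p/\Q_p)$, and $m_0$ is anti-invariant.

\begin{proposition}\label{prop:main}
The element $\log_E\res_px$ is a non-zero multiple of $P$.
\end{proposition}

\begin{proof}
We first describe the action of $G_{\Q_p}$ on the span of $w_0,w_1^-,w_2^-$. The deformation of $W$ is the sum of two parts. The dihedral part is $\eps\lambda J$, where $J$ swaps $w_1^+$ and $w_1^-$ and kills $W^{(2)}$, and $\lambda$ is the cocycle in $L(\eta_K)$ extending $b\log(v/\bar v)$. The part coming from $X_1$ and $X_2$ exchanges $W^{(1)}$ and $W^{(2)}$.

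In this span, the coefficient of $w_0$ can be read off as the coefficient of either $w_1^+$ or $w_2^+$. Using the first for $w_1^-$ and the second for $w_2^-$, we find that
\[
\sigma w_1^-\equiv\eta_K(\sigma)\big(w_1^-+\eps\lambda(\sigma)w_0\big),\qquad \sigma w_2^-\equiv\eta_K(\sigma)w_2^-
\]
modulo $\eps w_1^-$ and $\eps w_2^-$. Also $\sigma w_0=(1+\eps\delta_\eps(\sigma))w_0$ for a homomorphism $\delta_\eps$, so that $\widetilde\delta=\delta(1+\eps\delta_\eps)$.

Let $z_\eps$ and $y_\eps$ be the coefficients of $\eps$ in $z$ and $y$. As $y_0=0$, the function $y_\eps$ is a homomorphism. The coefficient of $\eps\,v^+\otimes w_0$ in the cocycle relation is
\[
dz_\eps+\delta_\eps\cup z_0+\lambda\cup m_0+q_E\cup y_\eps=0.
\]
Hence $y_\eps\cdot q_E=\delta_\eps\cdot z_0+\inv(\lambda\cup m_0)$. Finiteness of $Z$ gives $y_1\wedge\delta_\eps=-c_0(\delta_\eps\cdot z_0)$. Together with \eqref{eq:first order} and \eqref{eq:c0}, these give
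\begin{align*}
y\wedge(\widetilde\delta-1)&=s^2\,(y_1\wedge\delta_1)+s\eps\,(y_\eps\wedge\delta_1+y_1\wedge\delta_\eps)\\
&=-c_0\,s\,\big(s\,(\delta_1\cdot z_0)-\eps\inv(\lambda\cup m_0)\big).
\end{align*}
Note that the two terms involving $\delta_\eps$ have cancelled.

Restriction to $K_p$ doubles invariants. Over $K_p$, the cup product is evaluation of a homomorphism on $K_p^\times$, up to a universal sign. The cyclotomic character sends the Artin symbol of a unit $v$ to $(\N v)^{-1}$, and $\delta_1$ kills $q_E$. So $\delta_1$ corresponds to $(\log_E)^+$, while $\lambda$ corresponds to $b(\log_E)^-$. Therefore
\begin{equation}\label{eq:galois side}
y\wedge(\widetilde\delta-1)=\pm\tfrac{c_0}2\,s\,\big(s(\log_E\res_px)^+-b\eps(\log_E\res_px)^-\big).
\end{equation}
Since $b\neq0$, comparing the coefficients of $s^2$ and $s\eps$ with those in \eqref{eq:analytic side} proves the proposition.
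\end{proof}

Now let $\tau$ be an RM point and $\chi$ a character of $\mathrm{Pic}^+(\cO_\tau)$. If $P_\chi\neq0$, then by Lemma \ref{lem:functional} and Corollary \ref{cor:nonvanishing}, $\chi$ is the first member of an admissible pair, and $\log_EP_\chi$ is a multiple of $P$. Proposition \ref{prop:main} gives $\mathcal{S}_\chi\in\h^1_f(K,V\otimes\chi)$ with $\res_p\mathcal{S}_\chi=P_\chi$. If $P_\chi=0$, put $\mathcal{S}_\chi=0$.

Restriction identifies $\h^1_f(K,V\otimes\chi)$ with the $\chi^{-1}$-eigenspace of $\h^1_f(H_\tau,V)$. So the average $\mathcal{S}_\tau$ of the $\mathcal{S}_\chi$ satisfies
\[
\res_p(\sigma_\fb^{-1}\mathcal{S}_\tau)=\frac1{[H_\tau:K]}\sum_\chi\chi(\fb)P_\chi=P_{\fb*\tau}.
\]
These are linear equations over $\Q_p$. They have a solution over $L$, and hence one over $\Q_p$. \qed

\subsection{Proof of Theorem \ref{thm:B}}
Take an admissible pair with $\chi_1=\chi$. Put $\mathcal{U}=V\otimes W^{(1)}$ and $\mathrm{Sel}=\h^1_f(\Q,\mathcal{U})$. Since $\chi^2\neq1$, the representation $\mathcal{U}$ is absolutely irreducible. Composing $J$ with the self-duality of $V\otimes W$ gives a perfect $G_K$-equivariant pairing $B:\mathcal{U}\times\mathcal{U}\to L(1)$. We have $B(\sigma_0v,\sigma_0v')=B(v,v')$, because $\sigma_0$ anticommutes with $J$ and $\cyc(\sigma_0)=-1$.

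For $\tau',\tau''\in G_F$, define a bilinear form on $\mathrm{Sel}$ by
\[
B_{\tau',\tau''}(x,x')=B\big(x(\tau'),x'(\tau'')\big)-B\big(x(\tau''),x'(\tau')\big).
\]
Restriction to $G_F$ is injective on $\mathrm{Sel}$, by the central element of \S\ref{sec:primes}. So if $x$ and $x'$ are linearly independent, irreducibility shows that the values of $(x,x')$ on $G_F$ span $\mathcal{U}\oplus\mathcal{U}$. In that case some $B_{\tau',\tau''}(x,x')$ is non-zero.

Choose finitely many pairs $(\tau_i',\tau_i'')$ whose forms $B_i$ span the space of all these forms. Carry out the construction with $\tau_i=[\tau_i',\tau_i'']$. It gives a class $x\in\mathrm{Sel}$, non-zero by Proposition \ref{prop:main}. It suffices to show that
\begin{equation}\label{eq:radical}
B_i(x,x')=0\qquad\text{for all }x'\in\mathrm{Sel}\text{ and }1\leq i\leq\ell.
\end{equation}

Fix $x'$ and $i$, and set $s=0$. Let $\kappa_0$ be the reduction of $\kappa$. By Lemma \ref{lem:Zfinite}, we can add to $x'$ a Selmer class for $W^{(2)}$ so that the $w_1^+$- and $w_2^+$-components at $p$ agree. The resulting class $x''$ comes from $\cF$ at $p$. As $\sigma_0-1$ is invertible on $V\otimes W$, we may adjust $\kappa_0$ and $x''$ by coboundaries so that they vanish at $\sigma_0$. They then vanish at every $\sigma_j$. We adjust the $\kappa_k$ by the coboundary of the same vector as $\kappa_0$.

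The class of $J\kappa_0\cup x''=B(x\cup x')$ in $\h^2(G_{K,\Sigma},L(1))$ is locally trivial, and hence trivial. Write $J\kappa_0\cup x''=d\omega$. The cochain $\omega$ satisfies
\[
\omega(\sigma\sigma')=\omega(\sigma)+\sigma\omega(\sigma')-B\big(x(\sigma),\sigma x'(\sigma')\big).
\]
It follows that $\omega(\tau_i)=\omega(\sigma_0^{-1}\tau_i\sigma_0)=-B_i(x,x')$. Since $\sigma_i^2=\sigma_0^2\cdot\sigma_0^{-1}\tau_i\sigma_0\cdot\tau_i$, we get
\begin{equation}\label{eq:omega}
\omega(\sigma_i^2)-\omega(\sigma_0^2)=-2B_i(x,x').
\end{equation}

After scaling by fixed powers of $p$, we may assume that all these cochains are integral, and that $x''$ is integrally trivial at $S$ and integrally balanced at $p$. Fix $n$, take $k$ large in our subsequence, and work modulo $p^n$. The coefficient $\kappa^{(i)}$ of $\eps_i$ in $\kappa_k$ satisfies $d\kappa^{(i)}=-\lambda_i\cup J\kappa_0$ on $G_K$. Hence
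\[
\zeta=\kappa^{(i)}\cup x''-\lambda_i\cup\omega
\]
is a $2$-cocycle of $G_K$ in $(\oo/p^n)(1)$, and its local invariants sum to zero. We compute them.
\begin{itemize}
\item Outside $\Sigma$ and $Q$, the cocycle $\zeta$ is unramified, so the invariant is zero.
\item Above $\Sigma$, the character $\lambda_i$ vanishes. Above $S$ the class $x''$ is trivial. At $p$ both $\kappa^{(i)}$ and $x''$ come from the isotropic submodule $\cF$. So these invariants are zero.
\item At $q_j$, the unramified cocycle $x''$ vanishes modulo $p^n$, because $\sigma_{j,k}$ is close to $\sigma_j$. So $\omega$ is locally the Kummer class of a unit, whose residue symbol is $\omega(\sigma_j^2)$. The invariant is the value of $\lambda_i$ on this unit, up to a sign independent of $j$.
\end{itemize}
By the definition of $\lambda_i$, the sum is $\pm h\big(\omega(\sigma_i^2)-\omega(\sigma_0^2)\big)$. This vanishes modulo $p^n$ for every $n$, and \eqref{eq:omega} gives \eqref{eq:radical}.

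Thus $\mathrm{Sel}$ is spanned by $x$, and Proposition \ref{prop:main} gives the statement about $\res_p$. The last assertion follows from the Kummer map, since $\chi$ and $\chi^{-1}$ have the same multiplicity in $E(H_\tau)\otimes\overline\Q$. \qed

\subsection{Concluding remarks}
\begin{itemize}
\item[(1)] We do not prove that $P_\tau$ is algebraic. Suppose that $\chi^2\neq1$, that $P_\chi\neq0$, and that the $p$-primary Tate--Shafarevich group is finite. Then Theorem \ref{thm:B} shows that $P_\chi$ is a $p$-adic multiple of a generator of the relevant Mordell--Weil eigenspace. The algebraicity of that one scalar remains open, as does the relation with $L'(E/K,\chi,1)$.
\item[(2)] The conjectures of \cite{RS12} in higher weight, and of \cite{VW21} for Bianchi forms, are not proved here. The first would need a finite slope version of Appendix \ref{app}. The second would need a substitute for diagonal classes.
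\end{itemize}

\appendix
\section{The reciprocity law with torsion coefficients}\label{app}

Our forms $g_j$ exist only modulo $p^k$, at a level that varies with $k$. We therefore need the reciprocity law for diagonal classes with no denominators. We deduce this from the published law.

Let $N$ be prime to $p$. Let $\TT(N)$ be the algebra generated over $\Lambda$ by $U_p$, the diamond operators and the good Hecke operators acting on $\bS(N)$. Let $\fm_0,\fm_1,\fm_2$ be maximal ideals, of weights congruent to $2,1,1$ modulo $p-1$, whose residual representations are absolutely irreducible and $p$-distinguished. Let $\bH_i$ be the $\fm_i$-part of the inverse limit of the Tate modules of the $J_1(Np^m)$, with coefficients in $\oo$.

Write $k_0,k_1,k_2$ for the weight variables and $\Lambda_3=\Lambda^{\widehat\otimes3}$. Put $s=(k_0-k_1-k_2)/2$ and
\[
\bH^\dagger=\bH_0\widehat\otimes\bH_1\widehat\otimes\bH_2\big(\tfrac{4-k_0-k_1-k_2}2\big).
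\]
The balanced submodule $\cF\subset\bH^\dagger$ is spanned by the tensors with at least two factors in $\bH_i^+$. It has $\bH_0^-\widehat\otimes\bH_1^+\widehat\otimes\bH_2^+$, twisted as above, as a quotient. For a module that is unramified up to a cyclotomic twist, let $\mathbf{D}$ denote the integral Dieudonn\'e module of its unramified twist.

\begin{theorem}\label{thm:cited}
\begin{itemize}
\item[(i)] \emph{(Ohta; see \cite{Oht95} and \cite[\S7]{KLZ17}.)} The modules $\bH_i^\pm$ are free over $\Lambda$. There are Hecke-equivariant isomorphisms $\mathbf{D}(\bH_i^-)\cong\bS(N)_{\fm_i}$ and $\mathbf{D}(\bH_i^+)\cong\Hom_\Lambda(\bS(N)_{\fm_i},\Lambda)$.
\item[(ii)] \emph{(\cite[\S2 and Thm.~5.12]{DR22b}; see also \cite[Thm.~A]{BSV22a}.)} There is a class $\kappa_N\in\h^1(G_{\Q,Np},\bH^\dagger)$ with the following properties after tensoring with the fraction field of $\Lambda_3$. Its restriction at $p$ comes from $\cF$. The Perrin-Riou logarithm of its projection to $\bH_0^-\widehat\otimes\bH_1^+\widehat\otimes\bH_2^+$ corresponds under \emph{(i)} to the bilinear map
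\[
(G_1,G_2)\longmapsto\eord\big(d^sG_1^{[p]}\cdot G_2\big)_{\fm_0}.
\]
\end{itemize}
\end{theorem}

In the references, (ii) is stated for each self-dual triple of Hida families and each triple of test vectors of level $N$. Test vectors span over the fraction field, and on the remaining triples both sides vanish by equivariance for the tame diamond operators. Conventions differ by units and by tame Atkin--Lehner involutions. These are integral automorphisms, and they twist eigenvalues by the tame character. Such twists have no effect below, where the first tame character and the product of the other two are trivial.

\begin{lemma}\label{lem:torsionfree}
Suppose that $G_{\Q_p}$ acts on $\bH_0^-\widehat\otimes\bH_1^+\widehat\otimes\bH_2^+$, with the above twist, through a residually trivial character. Then Theorem \ref{thm:cited}(ii) holds integrally.
\end{lemma}

\begin{proof}
The logarithm takes values in a torsion-free module. So it is enough to show that $\h^1(\Q_p,\bH^\dagger/\cF)$ is torsion-free over $\Lambda_3$. For this it suffices that $\h^0(\Q_p,\mathcal{M}/\varpi\mathcal{M})=0$ for each of the four graded pieces $\mathcal{M}$ and each prime element $\varpi\in\Lambda_3$. On three of the pieces the residual character is non-trivial, and this is clear.

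The fourth piece is $\bH_0^-\widehat\otimes\bH_1^-\widehat\otimes\bH_2^-$, on which inertia acts through the twist. So the only $\varpi$ to consider is the one defining the plane $k_0+k_1+k_2=4$. We must show that no product of three $U_p$-eigenvalues is identically $1$ on this plane.

Suppose that one is. Near a generic integer point $(k_0,k_1,k_2)$ of the plane, the three eigenvalues are analytic functions, each of its own weight. Differentiating along the plane shows that their logarithmic derivatives are equal and constant. Their product near this point is therefore an exponential function of the sum of the weights minus $4$. Its values $u_j$ at $(k_0+j,k_1+j,k_2+j)$ thus satisfy $u_{2j}=u_j^2$ for sufficiently divisible $j$. But for large $j$, Deligne's theorem shows that $u_j$ is algebraic of complex absolute value $p^{(1+3j)/2}$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:integral}
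Let $A=A_k$, and suppose we are given the following.
\begin{itemize}
\item Weight one eigenvectors $G_1,G_2\in\bS(N)\otimes_\Lambda A$ for $\TT(N)$, each with a unit Fourier coefficient, and with mutually inverse tame characters. Their Galois representations $\rho_1,\rho_2$ are residually absolutely irreducible and $p$-distinguished.
\item A functional $\vartheta:\bS(N)\to A$, equivariant for $\TT(N)$ with the eigenvalues of $\hf$.
\end{itemize}
Suppose that the character $\widetilde\delta$ of $\bV^-\otimes\rho_1^+\otimes\rho_2^+$ is residually trivial. Then there is a cocycle of $G_{\Q,Np}$ in $\bV\otimes\rho_1\otimes\rho_2$, with balanced values on $G_{\Q_p}$, whose projection $y$ to $A(\widetilde\delta)$ satisfies
\[
y\wedge(\widetilde\delta-1)=\vartheta\big(\eord(d^sG_1^{[p]}\cdot G_2)\big).
\]
\end{proposition}

\begin{proof}
Let $\fm_0,\fm_1,\fm_2$ be the maximal ideals of $\hf,G_1,G_2$. By residual irreducibility \cite{Car94}, we have $\bH_i=\rho_{\fm_i}\otimes\mathcal{N}_i$, where $\rho_{\fm_i}$ is the Galois representation over $\TT(N)_{\fm_i}$ and $\mathcal{N}_i$ is a Hecke module with trivial Galois action. Since $\fm_i$ is $p$-distinguished, $\bH_i^\pm=\rho_{\fm_i}^\pm\otimes\mathcal{N}_i$. The modules $\mathbf{D}(\rho_{\fm_i}^\pm)$ are free of rank one, so $\mathbf{D}(\bH_i^\pm)\cong\mathcal{N}_i$.

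By Theorem \ref{thm:cited}(i), the data $\vartheta,G_1,G_2$ thus define Hecke-equivariant maps $\mathcal{N}_i\to A$. These give a Galois-equivariant map
\[
\bH^\dagger\to\bV\otimes\rho_1\otimes\rho_2
\]
respecting the filtrations. By Lemma \ref{lem:torsionfree}, the image of $\kappa_N$ is balanced. The Perrin-Riou logarithm of its projection is $\vartheta(\eord(d^sG_1^{[p]}\cdot G_2))$, up to a unit depending on bases.

It remains to identify the logarithm. Let $\Lambda_2=\oo[[X_1,X_2]]$, where $X_i=\gamma_i-1$, be the Iwasawa algebra of the maximal abelian pro-$p$ quotient of $G_{\Q_p}$. The maximal pro-$p$ quotient is free on $\gamma_1,\gamma_2$. So for a compact $\Lambda_2$-module $\mathcal{M}$, evaluating cocycles at the $\gamma_i$ gives
\[
\h^1(\Q_p,\mathcal{M})=\mathcal{M}^2/\{(X_1m,X_2m):m\in\mathcal{M}\}=\h^1(\Q_p,\Lambda_2)\otimes_{\Lambda_2}\mathcal{M}.
\]
On this component of weight space, the Perrin-Riou logarithm is integral and functorial in $\mathcal{M}$ \cite[\S8.2]{KLZ17}. It is therefore the base change of a linear map
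\[
\Lambda_2^2/\Lambda_2\cdot(X_1,X_2)\to\Lambda_2.
\]
Every such map is a multiple of $(m_1,m_2)\mapsto m_1X_2-m_2X_1$. So over $A$ the logarithm is $y\mapsto a\cdot y\wedge(\widetilde\delta-1)$ for some $a\in A$. Multiplying the class by $a$ and by a unit, and choosing a representative with balanced values on $G_{\Q_p}$, completes the proof.
\end{proof}

\end{document}
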